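\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\di}{\partial}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Sharp lower bounds for the Kobayashi metric]{Sharp lower bounds for the Kobayashi metric near points of finite and infinite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
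On a bounded pseudoconvex domain with $C^2$ boundary, the $f$-Property implies $K(z,X)\gtrsim f(\delta^{-1})|X|$, where $K$ is the Kobayashi metric and $\delta$ is the boundary distance. No integrability condition on $f$ is needed. For $C^k$ boundaries we also find the sharp coefficient of the normal component of $X$. Near a point of finite type $m$ in $\C^n$ we obtain $K(z,X)\gtrsim\delta^{-1/m_*}|X|+\delta^{-1}|\di r(X)|$, where $r$ is a defining function and $m_*=2(m/2)^{n-1}$. In particular, there is no logarithmic loss in the normal direction.
\\[2mm]{\it Mathematics Subject Classification}: 32F45, 32T25, 32H35
\\[1mm]{\it Key words and phrases}: Kobayashi metric, $f$-Property, D'Angelo type, proper holomorphic map
\end{abstract}

\maketitle\tableofcontents

\section{Introduction}

Let $\Om\subset\C^n$, $n\ge2$, be a bounded pseudoconvex domain with a $C^2$ defining function $r$ near $z_o\in b\Om$. Write $\LL u(X)=\sum u_{z_i\bar z_j}X_i\bar X_j$ for the Levi form. Given a nondecreasing $f:[1,\infty)\to[1,\infty)$, the domain has the \emph{$f$-Property} at $z_o$ if, for some neighborhood $U$ of $z_o$ and all small $\delta>0$, there is a function $\phi_\delta$ such that
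\begin{enumerate}
\item[(i)] $\phi_\delta$ is plurisubharmonic on $U\cap\Om$, with values in $[-1,0]$;
\item[(ii)] $\LL\phi_\delta(X)\gtrsim f(\delta^{-1})^2|X|^2$ on $U\cap\{-\delta<r<0\}$, in the sense of distributions.
\end{enumerate}
The symbols $\lesssim$, $\gtrsim$, $\approx$ hide uniform positive constants. This asks less than the definition in \cite{Kha13}: there is no gradient bound, and no condition outside $\Om$. The choice $f\equiv1$ is always allowed.

Let $\Delta(a,\rho)$ be the disc with center $a$ and radius $\rho$, and put $\Delta_\rho=\Delta(0,\rho)$, $\Delta=\Delta_1$. The Kobayashi metric is
$$K(z,X)=\inf\{\alpha>0:\ \exists\,\varphi:\Delta\to\Om\text{ holomorphic},\ \varphi(0)=z,\ \alpha\varphi'(0)=X\}.$$
In estimates for $K(z,X)$, $\delta=\delta_\Om(z)$ is the distance to $b\Om$, and derivatives of $r$ are taken at $z$. Our starting point is a theorem of Khanh.

\begin{theorem}[\cite{Kha13}]\label{old}
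If the $f$-Property in the sense of \cite{Kha13} holds at $z_o$ and $g(t)^{-1}:=\int_t^\infty\frac{da}{af(a)}$ is finite, then $K(z,X)\gtrsim g(\delta^{-1})|X|$ near $z_o$.
\end{theorem}

We remove the integrability condition, replace $g$ by $f$, and add a normal term. Put
$$h_k(x)=x^{1/k}\Big(\log\frac ex\Big)^{1-1/k}\quad(0<x\le1),\qquad h_k(x)=1\quad(x\ge1).$$

\begin{theorem}\label{main}
Let $b\Om$ be of class $C^k$ near $z_o$, where $k\ge2$ is an integer, and let the $f$-Property hold at $z_o$. Then, for all $z\in\Om$ near $z_o$ and all $X\in\C^n$,
\begin{equation}\label{K1}
K(z,X)\gtrsim f(\delta^{-1})|X|+h_k\big(\delta f(\delta^{-1})^k\big)\frac{|\di r(X)|}{\delta}.
\end{equation}
\end{theorem}

For $f(t)\approx\log^st$, Theorem~\ref{old} gives the rate $\log^{s-1}$ if $s>1$ and does not apply if $s\le1$. Theorem~\ref{main} gives $\log^s$ for every $s>0$. If $f(t)\gtrsim t^{1/k}$, the second term in \eqref{K1} is comparable to $|\di r(X)|/\delta$. This cannot be improved, since $K(z,X)\le|X|/\delta$.

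At points of finite type we do not need the functions $\phi_\delta$.

\begin{theorem}\label{finite}
Let $b\Om$ be $C^\infty$ near $z_o$, with smooth defining function $r$, and let the D'Angelo type at $z_o$ be at most $m$. Put $m_*=2(m/2)^{n-1}$. Then, for all $z\in\Om$ near $z_o$ and all $X\in\C^n$,
\begin{equation}\label{K2}
K(z,X)\gtrsim\frac{|X|}{\delta^{1/m_*}}+\frac{|\LL r(X)|^{1/2}}{\delta^{1/2}}+\frac{|\di r(X)|}{\delta}.
\end{equation}
\end{theorem}

Integrating the last term along paths, and using $K(z,X)\le|X|/\delta$ for the upper bounds, gives the following.

\begin{corollary}
On a smoothly bounded pseudoconvex domain of finite type in $\C^n$, $K(z,X)\approx\delta^{-1}$ for the unit normal $X$. The Kobayashi distance from a fixed point to $z$ is comparable to $\log\delta^{-1}$ as $z\to b\Om$.
\end{corollary}

Both theorems are sharp.

\begin{theorem}\label{sharp}
1) Let $k\ge2$, and let $f$ be continuous and strictly increasing to $\infty$, with $f(t)^k/t$ decreasing to $0$. Let $\gamma(\delta)\to\infty$ as $\delta\to0$. There is a domain in $\C^2$ satisfying the hypotheses of Theorem~\ref{main} for which \eqref{K1} becomes false if either term is multiplied by $\gamma(\delta)$.

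2) For every $n\ge2$ and every even $m$, the exponent $1/m_*$ in \eqref{K2} cannot be increased.
\end{theorem}

We now compare these results with earlier work. The size of $K$ was determined by Graham \cite{Gra75} on strongly pseudoconvex domains and by Catlin \cite{Cat89} on domains of finite type in $\C^2$. Bounds of the form $\delta^{-\epsilon}|X|$ in $\C^n$ appear in \cite{DF79} for real analytic boundaries and in \cite{Cho92,Edi26} for finite type. The explicit exponent in \cite{Kha13}, which comes from \cite{Cat87}, is $\epsilon=m^{-n^2m^{n^2}}$.

For the normal component, Fu \cite{Fu09} proved $K\gtrsim\delta^{-2/3}|\di r(X)|$ on $C^3$ pseudoconvex domains. The case $f\equiv1$ of \eqref{K1} gives the coefficient $(\delta^{-1}\log\delta^{-1})^{1-1/k}$ on every $C^k$ pseudoconvex domain; see also Remark~\ref{cone}. Forn\ae ss and Lee \cite{FL09} showed that the coefficient $\delta^{-1}$ can fail for $C^\infty$ boundaries.

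The closest work is that of Edigarian \cite{Edi26}, who proved that domains of finite type are Kobayashi complete. On such domains he obtained
$$K(z,X)\gtrsim\frac{\log\log\delta^{-1}}{\log\delta^{-1}}\cdot\frac{|\di r(X)|}{\delta},$$
and a lower bound of order $(\log\log\delta^{-1})^2$ for the distance. We share several tools with his paper: mean value estimates along discs, Taylor polynomials of $r$, the Riesz representation, and the ideals of D'Angelo \cite{DA82}. His logarithm comes from approximating a disc by a polynomial of degree $\log\delta^{-1}$. The main new ingredient here is Theorem~\ref{poly}, which replaces that step by an estimate that is uniform over all discs.

As in \cite{Kha13}, there is an application to mappings.

\begin{theorem}\label{maps}
Let $\Om,\Om'\subset\C^n$ be bounded pseudoconvex domains with $C^2$ boundaries. Suppose that $-(-r)^\eta$ is strictly plurisubharmonic on $\Om$ for a $C^2$ defining function $r$ and some $0<\eta\le1$. Suppose that $\Om'$ has the $f$-Property at each boundary point, where $f(t)/t$ is nonincreasing and $g(t)^{-1}=\int_t^\infty\frac{da}{af(a)}<\infty$. Then every proper holomorphic map $\Psi:\Om\to\Om'$ extends continuously to $\bar\Om$, and
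$$|\Psi(z)-\Psi(w)|\lesssim g(|z-w|^{-\eta})^{-1}\qquad(0<|z-w|\le1).$$
\end{theorem}

For $f\approx\log^s$ this requires $s>1$, whereas the result in \cite{Kha13} requires $s>2$.

Section~2 contains the estimate for polynomials. Theorems~\ref{main} and \ref{finite} are derived from it in Sections~3 and 4. Section~5 gives the examples, and Section~6 treats proper maps.

\section{Polynomials along analytic discs}

The polarization of a real polynomial $P(z)=\sum c_{\alpha\beta}z^\alpha\bar z^\beta$ is $P(z,w)=\sum c_{\alpha\beta}z^\alpha\bar w^\beta$. Integrals over discs are taken with respect to area.

\begin{theorem}\label{poly}
Given $n$, $k\ge2$ and $M$, there are $\rho,C>0$ with the following property. Let $P$ be a real polynomial on $\C^n$ of degree at most $k$ such that
\begin{equation}\label{almost}
\LL P(X)\ge-M|X|\big(|X|+|\di P(X)|\big)\qquad\text{on }\{|z|<2\}.
\end{equation}
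Let $\varphi:\Delta\to\C^n$ be holomorphic, with $|\varphi|\le1$ and $\int_\Delta|P\circ\varphi|^{1/2}\le M$. Then
$$|P(\varphi(\zeta),\varphi(\omega))|\le C\qquad(\zeta,\omega\in\Delta_\rho).$$
\end{theorem}

No bound on the coefficients of $P$ is assumed. Hypothesis \eqref{almost} cannot be dropped: for $P=4e^{2\lambda}\Re(z_1\bar z_2)$ and $\varphi=\frac12e^{-\lambda}(e^{\lambda\zeta},e^{-\lambda\zeta})$ we get $P\circ\varphi=\cos(2\lambda\Im\zeta)$.

There are five steps. Step~1 collects tools. Step~2 shows that plurisubharmonicity excludes the behavior in this example. Step~3 deduces that the polarization can be large only if a Wronskian is small. Step~4 uses a small Wronskian to lower the rank of $P$. Step~5 removes an auxiliary bound by rescaling.

\medskip\noindent{\it Proof of Theorem~\ref{poly}.}

\medskip\noindent{\bf Step 1.} We use four facts.

\smallskip
(A) \emph{Let $u(\zeta,\omega)$ be holomorphic in $(\zeta,\bar\omega)$ on $\Delta(a,R)^2$, with $|u|\le e^\lambda$, $\lambda\ge0$, and $|u(\zeta,\zeta)|\le1$. Then $|u(\zeta,\omega)|\le e^{2\lambda|\zeta-\omega|/R}$ on $\Delta(a,R/2)^2$.}

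Put $c=(\zeta+\omega)/2$ and $v=(\zeta-\omega)/2$. The function $t\mapsto u(c-itv,c-i\bar tv)$ is holomorphic for $|t|<R/|\zeta-\omega|$, is bounded by $1$ for real $t$, and equals $u(\zeta,\omega)$ at $t=i$. Apply the two constants theorem in the upper half disc.

\smallskip
(B) \emph{If $w$ is holomorphic on $\Delta$, $|w|\lesssim1$, and $\sup_{\Delta_{3/4}}|w|\ge e^{-\ell}$ with $\ell\ge1$, then $\min_{|\zeta|=\rho}|w|\ge e^{-C\ell}$ for a set of $\rho\in(1/2,3/4)$ of measure at least $1/8$.}

This is Cartan's minimum modulus estimate \cite[Lecture~11]{Lev96}.

\smallskip
(C) \emph{There is $\theta=\theta(p)\in(0,1]$ with the following property. If $H:\Delta_2\to\C^p$ is holomorphic, $|H|\le1$, and $W=\det(H,H',\dots,H^{(p-1)})$, then}
$$\kappa:=\min_{|a|=1}\sup_{\Delta_{1/2}}|a^*H|\lesssim\sup_{\Delta_{3/4}}|W|^\theta.$$

This is clear for $p=1$. Let $p>1$ and $\kappa>0$, and let $W_1$ be the Wronskian of $H_1,\dots,H_{p-1}$. By induction and (B), $|W_1|\gtrsim\kappa^C$ on a circle of radius in $(1/2,3/4)$. Near that circle, solve $H_p^{(i)}=\sum_{j<p}c_jH_j^{(i)}$, $0\le i\le p-2$. Differentiating, we find that $\sum c_j'H_j^{(i)}$ is $0$ for $i<p-2$ and $W/W_1$ for $i=p-2$. Hence $|c_j'|\lesssim|W|/|W_1|^2$. For a fixed $\zeta_0$ on the circle, it follows that
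$$\Big|H_p-\sum c_j(\zeta_0)H_j\Big|\lesssim\kappa^{-2C}\sup_{\Delta_{3/4}}|W|$$
on the circle, and so inside it. Thus $\kappa^{1+2C}\lesssim\sup_{\Delta_{3/4}}|W|$.

\smallskip
(D) \emph{Let $J$ be a Hermitian $p\times p$ matrix with $J^2=I$, and let $G=\{\gamma:\gamma^*J\gamma=J\}$. Every invertible matrix $T$ can be written as $T=\gamma Q$ with $\gamma\in G$ and $\|Q^{\pm1}\|^2=\|(T^*JT)^{\pm1}\|$. If $H$ is holomorphic and $|H(\omega)^*JH(\zeta)|\le B$ on $\Delta_{2\rho}^2$, then $|\gamma H|\le2\sqrt{B+1}$ on $\Delta_\rho$ for some $\gamma\in G$.}

Since $T^*JT$ has the signature of $J$, unitary diagonalization gives $T^*JT=Q^*JQ$ with the stated norms. Take $\gamma=TQ^{-1}$. For the second assertion, let $T$ be the operator from square summable sequences to $\C^p$ whose columns are the Taylor coefficients of $H(2\rho\zeta)$. (In our applications $H$ is holomorphic on a larger disc.) Parseval's identity gives $\|T^*JT\|\le B$. Add $p$ small columns so that $T$ is onto and this norm is at most $B+1$. Then apply the first assertion on $(\ker T)^\perp$.

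\medskip\noindent{\bf Step 2.} Put $N=\binom{n+k}{n}$ and $d=2N$. From now on we work with sequences, omit the index, and pass to subsequences freely. Constants do not depend on the index. Steps 2--4 prove the following.

\begin{proposition}\label{compact}
Consider a sequence of real polynomials $P$ of degree at most $k$, with $e^P$ plurisubharmonic on $\{\|z\|_\infty<2\}$, and of holomorphic maps $\varphi:\Delta\to\{\|z\|_\infty\le1\}$. Suppose that $P\circ\varphi$ is bounded in $C^d(\Delta)$. Then a subsequence of $u(\zeta,\omega)=P(\varphi(\zeta),\varphi(\omega))$ is uniformly bounded on a fixed neighborhood of $(0,0)$.
\end{proposition}

A \emph{model of rank $p$} consists of a fixed matrix $J$ as in (D), positive numbers $\eps\to0$, and holomorphic polynomial maps $F:\C^n\to\C^p$ and $Y:\C^n\to\C^q$ of degree at most $k$. Here $q$ is fixed and $z_1,\dots,z_n$ are among the components of $Y$. For some fixed $R,C>0$ we require:
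\begin{enumerate}
\item[(a)] $\|Y\circ\varphi\|_\infty\le1$ on $\Delta_R$;
\item[(b)] $|P(z,w)-F(w)^*JF(z)|\le\eps$ whenever $\|Y(z)\|_\infty<2$ and $\|Y(w)\|_\infty<2$;
\item[(c)] $|u|\le\eps^{-C}$ on $\Delta_R^2$.
\end{enumerate}
A model of rank at most $N$ exists: diagonalize $(c_{\alpha\beta})$, take $Y=z$, and take $\eps$ small enough. In any model we may replace $F$ by $\gamma F$ with $\gamma\in G$.

If $J$ is indefinite, choose unitary coordinates on $\C^p$ in which $F=(\xi,\eta,Z)$ and
\begin{equation}\label{hyp}
F^*JF=\sum_{j=1}^{p_0}(\xi_j\bar\eta_j+\bar\xi_j\eta_j)\pm|Z|^2.
\end{equation}
A \emph{partial sum} is the sum of a nonempty subset of the $2p_0$ terms $\xi_j\bar\eta_j$, $\bar\xi_j\eta_j$.

\begin{lemma}\label{alg}
There is an integer $b=b(n,k,p,q)\ge2$ with the following property. Given a model with indefinite $J$, and numbers $T\to\infty$ with $T=O(\log\eps^{-1})$, there are no points $z^0,\dots,z^b$ such that
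$$\|Y(z^i)\|_\infty\le1,\qquad|Z(z^i)|\le e^{o(T)},\qquad\log|\beta(z^i)|=o(T)$$
for all $i$ and all partial sums $\beta$, and $\log|\xi_1(z^{i+1})/\xi_1(z^i)|\gtrsim T$ for $i<b$.
\end{lemma}

\begin{proof}
Suppose that such points exist. For a suitable $E=e^{o(T)}\ge2$ they lie in
$$\Sigma=\{z:\ \|Y\|_\infty\le1,\ |Z|\le E,\ E^{-1}\le|\beta|\le E\text{ for all partial sums }\beta\}.$$
This set belongs to a fixed semialgebraic family, with parameters $E$ and the coefficients of $F,Y$. We use uniform finiteness and definable choice for such families \cite[Chapters~3 and 6]{vdD98}. Let $b$ bound the number of components of $|\xi_1|(\Sigma)\subset\R$. Two of the $b+1$ numbers $|\xi_1(z^i)|$ lie in one component. So $|\xi_1|(\Sigma)$ contains an interval of logarithmic length $\gtrsim T$.

On this interval choose $s\mapsto z(s)\in\Sigma$ with $|\xi_1(z(s))|=s$, again from a fixed semialgebraic family. After a bounded number of subdivisions, each component $\chi$ of $(F,Y)\circ z$ is real analytic and satisfies an irreducible equation $\Pi(s,\chi(s))=0$ of bounded degree. For each $\chi\not\equiv0$, mark the complex zeros of the discriminant, the leading coefficient and the constant coefficient of $\Pi(s,\cdot)$. The number of marked points is bounded. Hence some annulus $|\log|s/s_1||<cT$ contains none of them and meets the positive axis inside a single subinterval.

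Substitute $s=s_1e^{Dt}$, where $s_1>0$ and $D$ is the factorial of the degree bound. Then $z$ continues to a $2\pi i$-periodic holomorphic function of $t$ on a strip $|\Re t|<2L+1$, with $L\approx T$. Each $\chi\not\equiv0$ has no zeros there. It is constant, or it takes each value a bounded number of times per period.

By Montel's theorem \cite{Mon27}, holomorphic functions that omit $0$ and take the value $2$ a bounded number of times form a normal family. Applied to $\chi(t+\cdot)/\chi(t)$ on $\Delta$, this bounds $\chi'/\chi$ on $|\Re t|\le2L$. The constant term in the Fourier expansion of $\chi'/\chi$ is a bounded integer $\kappa(\chi)$. The remaining terms sum to $O(e^{|\Re t|-2L})$ on $|\Re t|\le L$. Therefore
\begin{equation}\label{mono}
\chi(t)=\chi(0)e^{\kappa(\chi)t}\big(1+O(e^{-L})\big)\qquad(|\Re t|\le L).
\end{equation}

For real $t$ we have $z(t)\in\Sigma$. Since $E=e^{o(L)}$, \eqref{mono} has three consequences. First, $\|Y(z(t))\|_\infty<2$ on $|\Re t|\le L$. Second, $\kappa_j:=\kappa(\xi_j)=-\kappa(\eta_j)$, and $\kappa_1=D$. Third, a component of $Z$ with $\kappa\ne0$ is $O(Ee^{-L})$ on $|\Re t|\le2\pi$. On this last strip, (b) and \eqref{hyp} give
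$$P(z(t))=\Theta(\Im t)+O(e^{-cT}),$$
where
$$\Theta(y)=\text{const}+2\Re\sum_j(\xi_j\bar\eta_j)(z(0))\,e^{2i\kappa_jy}.$$
The coefficient of $e^{2iDy}$ in $\Theta$ is a partial sum at $z(0)$. Hence the nonnegative function $\Theta_1=\max\Theta-\Theta$ has mean at least $E^{-1}$. Also $\Theta_1\lesssim E$, so $1-e^{-\Theta_1}\gtrsim\Theta_1/E$. Let $\Theta_1(y_0)=0$. The submean inequality for $e^{P(z(t))}$ on $\Delta(iy_0,2\pi)$ yields
$$1\le\big(1+O(e^{-cT})\big)(1-cE^{-2}).$$
This is impossible, because $E=e^{o(T)}$.
\end{proof}

\noindent{\bf Step 3.} Take a model of rank $1\le p\le N$. After a fixed dilation of the disc variable we may assume $R=2$. Put
$$H=F\circ\varphi,\quad\HH=(H,H',\dots,H^{(p-1)}),\quad W=\det\HH,\quad S(\zeta,\omega)=\HH(\omega)^*J\HH(\zeta).$$
The entries of $S$ are derivatives of $H(\omega)^*JH(\zeta)$, which is within $\eps$ of $u$ by (a) and (b). Cauchy's estimates, the $C^d$ bound and (c) give, for $\zeta,\omega\in\Delta$,
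\begin{equation}\label{S}
\|S(\zeta,\zeta)\|\lesssim1,\qquad|W(\zeta)|^2=|\det S(\zeta,\zeta)|\lesssim1,\qquad\|S(\zeta,\omega)\|\le\eps^{-C}.
\end{equation}
Let $\ell=1+\log^+\big(1/\sup_{\Delta_{3/4}}|W|\big)\in[1,\infty]$.

\begin{lemma}\label{wr}
We have $\log\|S\|\le C\ell$ on $\Delta_{1/2}^2$.
\end{lemma}

\begin{proof}
Put $\psi(\rho)=\ell^{-1}\log\sup_{\Delta_\rho^2}\|S\|$, and suppose that $\psi(1/2)\to\infty$.

\emph{Choice of a circle.} Call $\rho\in(1/2,3/4)$ bad if $\psi(\rho+\log^{-2}\psi(\rho))>e\psi(\rho)$. The bad radii with $j\le\log\psi(\rho)<j+1$ form a set of diameter at most $j^{-2}$. So the measure of all bad radii tends to $0$. By (B), we can fix $\rho$ that is not bad and such that $|W|\ge e^{-C\ell}$ on $\Gamma=\{|\zeta|=\rho\}$. Write $\psi=\psi(\rho)$. By (A),
\begin{equation}\label{lip}
\log\|S(\zeta,\omega)\|\le C+C\ell\psi(\log\psi)^2|\zeta-\omega|
\end{equation}
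for $\omega\in\Gamma$ and $|\zeta-\omega|<\frac12\log^{-2}\psi$. For all other $\zeta,\omega\in\Gamma$, \eqref{lip} follows from the definition of $\psi$.

\emph{A path in a symmetric space.} Let $\mathcal X=G/(G\cap U(p))$, with base point $o$. It is a point if $J$ is definite. Otherwise it is a symmetric space of noncompact type, hence a CAT(0) space \cite[Chapter~II.10]{BH99}. Its unit speed geodesics are $t\mapsto\gamma a_to$ with $\gamma\in G$, where, in the coordinates \eqref{hyp},
$$a_t(\xi_j,\eta_j,Z)=(e^{\alpha_jt}\xi_j,e^{-\alpha_jt}\eta_j,Z),\qquad\alpha_1\ge\dots\ge\alpha_{p_0}\ge0,\quad\sum\alpha_j^2=1.$$
In particular $\operatorname{dist}(o,\gamma o)\approx\log\|\gamma\|$.

For $\zeta\in\Gamma$, (D) gives $\HH(\zeta)=\gamma_\zeta Q_\zeta$ with $\|Q_\zeta^{\pm1}\|\le e^{C\ell}$. Then $S(\zeta,\omega)=Q_\omega^*J\gamma_\omega^{-1}\gamma_\zeta Q_\zeta$, so
$$\log\|\gamma_\omega^{-1}\gamma_\zeta\|=\log\|S(\zeta,\omega)\|+O(\ell).$$
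By the maximum principle, $\log\|S\|=\ell\psi$ at some pair of points of $\Gamma$. Parametrize an arc between them by $\zeta(s)$, $0\le s\le1$, at constant speed, and put $x(s)=\gamma_{\zeta(s)}o$. The image of $x$ has diameter $O(\ell\psi)$, and
\begin{equation}\label{path}
\begin{split}
\operatorname{dist}(x(0),x(1))&\gtrsim\ell\psi,\\
\operatorname{dist}(x(s),x(s'))&\lesssim\ell+\ell\psi(\log\psi)^2|s-s'|.
\end{split}
\end{equation}
So $J$ is indefinite.

\emph{An almost geodesic piece.} We use a pigeonhole argument on scales, as in coarse differentiation \cite{EFW12}. Take $b$ from Lemma~\ref{alg}, and let
$$D_j=\max_{0\le i<b^j}\operatorname{dist}\big(x(ib^{-j}),x((i+1)b^{-j})\big).$$
The sequence $b^jD_j$ is nondecreasing. By \eqref{path}, it lies between $c\ell\psi$ and $C\ell\psi\log^2\psi$ as long as $b^j\le\sqrt\psi$. There are $\approx\log\psi$ such $j$. So for one of them $bD_{j+1}\le(1+o(1))D_j$. Put $T=D_j$. By \eqref{S},
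\begin{equation}\label{T}
\ell\sqrt\psi\lesssim T\lesssim\ell\psi\lesssim\log\eps^{-1}.
\end{equation}
Divide an interval realizing $D_j$ into $b$ equal parts. This gives $\zeta_0,\dots,\zeta_b\in\Gamma$ such that the points $x_i=\gamma_{\zeta_i}o$ satisfy $\operatorname{dist}(x_0,x_b)=T$ and $\operatorname{dist}(x_i,x_{i+1})\le(1+o(1))T/b$.

After replacing $F$ by some $\gamma F$, the geodesic from $x_0$ to $x_b$ is $a_to$. By the CAT(0) inequality, $x_i$ is within $o(T)$ of $a_{t_i}o$, where $t_i=iT/b$. Hence $\HH_i=a_{-t_i}\HH$ satisfies $\|\HH_i(\zeta_i)^{\pm1}\|\le e^{o(T)}$.

\emph{Construction of the points $z^i$.} By \eqref{lip}, $S(\zeta,\zeta_i)=\HH_i(\zeta_i)^*J\HH_i(\zeta)$ is bounded for $|\zeta-\zeta_i|<(\ell\psi^2)^{-1}$. This radius is $e^{-o(T)}$ by \eqref{T}. By Cauchy's estimates, on a smaller disc of radius $e^{-o(T)}$ the matrices $\HH_i$ and $\HH_i^{-1}$, and the derivatives of $\HH_i$ up to order $2p$, are bounded by $e^{o(T)}$.

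A partial sum has the form $\beta=F^*BF$, where $B$ is a fixed nonzero matrix with $a_t^*Ba_t=B$. The derivatives $\bar\di^j\di^l(\beta\circ\varphi)$, $0\le j,l<p$, form the matrix $\HH_i^*B\HH_i$. Its norm is at least $e^{-o(T)}$ throughout the disc, while the $C^{2p}$ norm of $\beta\circ\varphi$ is at most $e^{o(T)}$. Interpolating between $C^0$ and $C^{2p}$, we see that any subdisc of radius $e^{-o(T)}$ contains another such subdisc on which $|\beta\circ\varphi|\ge e^{-o(T)}$.

Apply this to the finitely many partial sums in turn. We obtain $z^i=\varphi(\zeta_i')$ with $|a_{-t_i}F(z^i)|\le e^{o(T)}$ and $\log|\beta(z^i)|=o(T)$ for all $\beta$. At $z^i$ we therefore have
$$|\xi_1|\le e^{\alpha_1t_i+o(T)},\qquad|\eta_1|\le e^{-\alpha_1t_i+o(T)},\qquad|\xi_1\eta_1|\ge e^{-o(T)}.$$
Thus $\log|\xi_1(z^i)|=\alpha_1t_i+o(T)$. Since $\alpha_1\ge p^{-1/2}$, this contradicts Lemma~\ref{alg}.
\end{proof}

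\noindent{\bf Step 4.} We prove Proposition~\ref{compact}. Among all models of all subsequences, take one of least rank $p$. If $p=0$, then $|u|\le\eps$ near $(0,0)$. If $\ell$ is bounded along a subsequence, Lemma~\ref{wr} gives the conclusion. It remains to exclude $p\ge1$ and $\ell\to\infty$.

In that case, replace $\eps$ by $\max(\eps,e^{1-\ell})$, which still tends to $0$. Conditions (a) and (b) persist. By \eqref{S} and Lemma~\ref{wr},
$$|W|\le\eps\ \text{ on }\Delta_{3/4},\qquad\|S\|\le\eps^{-C}\ \text{ on }\Delta_{1/2}^2.$$
Put $\sigma=\theta(p)/5$. By (A), $\|S\|\le\eps^{-\sigma}$ on $\Delta_{4\rho}^2$ for a small fixed $\rho$. By (D), we may assume $|H|\le\eps^{-\sigma}$ on $\Delta_{2\rho}$. Apply (C) to $\eps^\sigma H(\rho\zeta)$. It gives a unit vector $a$ with
$$|a^*H|\le C\eps^{\theta-\sigma}\le\eps^{3\sigma}\qquad\text{on }\Delta_{\rho/2}.$$
Append $\eps^\sigma F$ and $\eps^{-3\sigma}a^*F$ to $Y$. Then (a) holds on $\Delta_{\rho/2}$. Let $F^\perp=F-(a^*F)a$. On the new region $\|Y\|_\infty<2$,
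$$F(w)^*JF(z)=F^\perp(w)^*JF^\perp(z)+O(\eps^{2\sigma}).$$
Diagonalizing the form $J$ on $a^\perp$ gives a model of rank less than $p$, with $\eps^\sigma$ in place of $\eps$. This contradiction proves Proposition~\ref{compact}.

\medskip\noindent{\bf Step 5.} Suppose that Theorem~\ref{poly} fails. Take a sequence $(P,\varphi)$ whose $\nu$th term violates it with $\rho=1/\nu$ and $C=\nu$. Put $v=P\circ\varphi$.

For $0<\kappa\le1$, the polynomial $\kappa P$ also satisfies \eqref{almost}. Let $|a|\le1$, $A\ge1$ and $P_1=\kappa P+A|z-a|^2$. If $A|z-a|<1$, $|X|=1$ and $y=\kappa|\di P(X)|$, then
$$\LL P_1(X)+|\di P_1(X)|^2\ge A-M-(M+2)y+y^2.$$
So $e^{P_1}$ is plurisubharmonic on this ball once $A=A(M)$ is large. Take $a=\varphi(\zeta_0)$ with $|\zeta_0|\le1/2$, and dilate about $a$ by a fixed factor. Proposition~\ref{compact} then gives a fixed $t_0\in(0,1/4)$ with this property:

\smallskip
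$(*)$ If $t\le t_0$, $\kappa\le1$, and $\kappa v(\zeta_0+t\zeta)$ is bounded in $C^d(\Delta)$, then its polarization is bounded near $(0,0)$ along a subsequence.
\smallskip

Let $\Lambda=\max_{0\le j\le d}|D^jv|^{1/(j+5)}$, and let $\zeta_0$ maximize $(\frac12-|\zeta|)\Lambda(\zeta)$ on $\bar\Delta_{1/2}$. Suppose that this maximum tends to $\infty$. Then $t=1/\Lambda(\zeta_0)\to0$, and $\Lambda\le2/t$ on $\Delta(\zeta_0,t)$. The function $v_1(\zeta)=t^5v(\zeta_0+t\zeta)$ is bounded in $C^d(\Delta)$, and
$$\max_{j\le d}|D^jv_1(0)|=1,\qquad\int_\Delta|v_1|^{1/2}\le Mt^{1/2}\to0.$$
By $(*)$, a subsequence of $v_1$ converges in $C^\infty$ near $0$. The two displayed relations then contradict each other. So the maximum is bounded, and $v$ is bounded in $C^d(\Delta_{1/4})$. Now $(*)$ with $\zeta_0=0$, $\kappa=1$, $t=t_0$ contradicts the choice of the sequence. \qed

\section{Proof of Theorem~\ref{main}}

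Changing the defining function multiplies $\di r(X)$ by a factor $\approx1$ and adds $O(\delta|X|)$. In the smooth case it multiplies $\LL r(X)$ by such a factor and adds $O(|X||\di r(X)|+\delta|X|^2)$. So \eqref{K1} and \eqref{K2} do not depend on $r$. After a unitary change of coordinates we take
$$r=\Re z_n+r_0(z_1,\dots,z_{n-1},\Im z_n).$$
The derivatives of $r$ do not depend on $\Re z_n$. Hence $\LL r\ge0$ on $\ker\di r$ in a full neighborhood of $z_o$, and there
\begin{equation}\label{levi}
\LL r(X)\ge-C_0|X||\di r(X)|.
\end{equation}

Let $V$ be a small ball about $z_o$. Since $\Om$ is bounded, every disc in $\Om$ with center close to $z_o$ maps a fixed $\Delta_\rho$ into $V$. It is therefore enough to estimate $\varphi'(0)$ for holomorphic maps
\begin{equation}\label{disc}
\varphi:\Delta\to\Om\cap V,\qquad z=\varphi(0),\quad\delta=\delta_\Om(z).
\end{equation}

The first function in the next lemma is a local form of the Diederich--Forn\ae ss exhaustion \cite{DF77}.

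\begin{lemma}\label{psh}
For $A$ large and $V$ small, the following holds for all $a\in V$ and $t\in\R$. The function $-(-r)^{1/2}e^{-A|z-a|^2}$ is plurisubharmonic on $V\cap\Om$, and $(r+t)_+^2e^{A|z-a|^2}$ is plurisubharmonic on $V$.
\end{lemma}

\begin{proof}
Let $|X|=1$ and $A|z-a|\le1$. Write the first function as $-e^{-\psi}$ and put $y=|\di r(X)|/|r|$. By \eqref{levi},
$$\LL\psi(X)-|\di\psi(X)|^2\ge\tfrac12y^2-\tfrac12C_0y+A-(\tfrac12y+1)^2.$$
Where $r+t>0$, write the second function as $e^\psi$ and put $y=|\di r(X)|/(r+t)$. Then
$$\LL\psi(X)+|\di\psi(X)|^2\ge-2y^2-2C_0y+A+4y^2-4y.$$
For large $A$ both right sides are nonnegative for all $y$. At the zeros of the second function the submean inequality is trivial.
\end{proof}

In particular, every disc \eqref{disc} satisfies
\begin{equation}\label{mean}
\int_\Delta|r\circ\varphi|^{1/2}\lesssim\delta^{1/2}.
\end{equation}

\begin{lemma}\label{tang}
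Under the $f$-Property, every disc \eqref{disc} satisfies $|\varphi'|\lesssim1/f(\delta^{-1})$ on $\Delta_{1/4}$.
\end{lemma}

\begin{proof}
Write $f=f(\delta^{-1})$. For our $r$, condition (ii) holds on a strip $-b<r<0$ with $b\approx\delta$. For $j\ge0$ with $t=jb/4\le\sup_V|r|$, define on $V\cap\Om$
$$\phi^j(w)=\max\Big\{\phi_\delta(w+te_n),\ 16b^{-2}\big(r(w)+t+\tfrac b2\big)_+^2e^{A|w-z_o|^2}-1\Big\}.$$
The first entry is omitted where $r\ge-t$. The second entry is nonnegative where $r\ge-t-b/4$, so $\phi^j$ is plurisubharmonic. Moreover $|\phi^j|\lesssim(1+j)^2$, and $\phi^j$ equals the first entry on $-t-b<r<-t-b/2$. Hence $\Phi=\phi_\delta+\sum_j(1+j)^{-4}\phi^j$ satisfies
$$|\Phi|\lesssim1,\qquad\LL\Phi(X)\gtrsim f^2(1+|r|/\delta)^{-4}|X|^2\quad\text{on }V\cap\Om.$$
Put $y=1+|r\circ\varphi|/\delta$. The Riesz mass of $\Phi\circ\varphi$ on $\Delta_{1/2}$ is bounded, so $\int_{\Delta_{1/2}}f^2|\varphi'|^2y^{-4}\lesssim1$. Also
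$$(f|\varphi'|)^{1/8}=(f|\varphi'|y^{-2})^{1/8}y^{1/4}\le1+f^2|\varphi'|^2y^{-4}+y^{1/2}.$$
By \eqref{mean}, the left side has bounded integral over $\Delta_{1/2}$. It is subharmonic, so it is bounded on $\Delta_{1/4}$.
\end{proof}

Let $r_z$ be the Taylor polynomial of $r$ of degree $k$ at $z$.

\begin{lemma}\label{taylor}
Let $\varphi:\Delta\to V$ be holomorphic with $\varphi(0)=z$. Let $\mu>0$ and $c\in\R$ satisfy
$$\sup_\Delta|\varphi-z|^k\lesssim\mu,\qquad\int_\Delta|r\circ\varphi-c|^{1/2}\lesssim\mu^{1/2}.$$
Then $|r_z(\varphi(\zeta),\varphi(\omega))-c|\lesssim\mu$ on a fixed bidisc $\Delta_\rho^2$. In particular,
$$|\di r(\varphi'(0))|+|\LL r(\varphi'(0))|\lesssim\mu.$$
\end{lemma}

\begin{proof}
We may assume $s=\sup|\varphi-z|>0$. The polynomial $P(w)=(r_z(z+sw)-c)/\mu$ differs from $(r(z+sw)-c)/\mu$ by $O(s^k/\mu)=O(1)$ in $C^2(\{|w|<2\})$. So \eqref{levi} implies \eqref{almost}. Apply Theorem~\ref{poly} to $P$ and $(\varphi-z)/s$. The last assertion follows from Cauchy's estimates.
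\end{proof}

\begin{lemma}\label{normal}
Let $\varphi$ be as in \eqref{disc}, let $0<t\le1/4$, and put $\mu=\delta/\log t^{-1}$. If $|\varphi-z|^k\lesssim\mu$ on $\Delta_t$, then
$$t|\di r(\varphi'(0))|+t^2|\LL r(\varphi'(0))|\lesssim\mu.$$
\end{lemma}

\begin{proof}
Put $L=\log t^{-1}$ and $y=(-r\circ\varphi/\delta)^{1/2}$. By Lemma~\ref{psh}, $v=ye^{-A|\varphi-z|^2}$ is positive and superharmonic, with $v(0)\approx1$. Write $v=v_1+v_2$, where $v_2$ is the Green potential of the part of the Riesz measure in $\Delta_{\sqrt t}$.

Since $v_2(0)\le v(0)$, this part has mass $O(1/L)$. The Green functions have uniformly bounded mean oscillation, so $v_2$ has mean oscillation $O(1/L)$ on $\Delta_t$. The function $v_1$ is nonnegative and harmonic on $\Delta_{\sqrt t}$. By Harnack's inequality it oscillates by $O(\sqrt t)$ on $\Delta_t$.

Let $c\le v(0)$ be the mean of $v$ on $\Delta_t$. There $y=v(1+O(t^2))$, so $|y-c|$ has mean $O(1/L)$. Since
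$$|y^2-c^2|^{1/2}\le|y-c|+(2c|y-c|)^{1/2},$$
the mean of $|r\circ\varphi+c^2\delta|^{1/2}$ on $\Delta_t$ is $O(\mu^{1/2})$. Apply Lemma~\ref{taylor} to $\varphi(t\zeta)$.
\end{proof}

\noindent{\it Proof of Theorem~\ref{main}.} Put
$$\tau=1/f(\delta^{-1}),\quad x=\min(1,\delta\tau^{-k}),\quad\lambda=\log(e/x),\quad t=\tfrac14(x/\lambda)^{1/k}.$$
Then $\log t^{-1}\approx\lambda$. Lemma~\ref{tang} gives $|\varphi'(0)|\lesssim\tau$, and $|\varphi-z|^k\lesssim(t\tau)^k\le\delta/\lambda$ on $\Delta_t$. By Lemma~\ref{normal},
$$|\di r(\varphi'(0))|\lesssim\frac{\delta}{t\lambda}\approx\frac{\delta}{h_k(x)}.$$
These two bounds on $\varphi'(0)$ give \eqref{K1}. \qed

\begin{remark}\label{cone}
In a fixed cone $|X|\lesssim|\di r(X)|$, the function $h_k$ in \eqref{K1} can be replaced by $h_{2k}$, with the same argument. Indeed, with $\mu=\delta/\lambda$ we then have $|\varphi'(0)|\lesssim\mu/t$ and $t\gtrsim\mu^{1/k}$. So $|\varphi-z|\lesssim\mu/\sqrt t+t\tau\lesssim\mu^{1/k}$ on $\Delta_{\sqrt t/2}$, and Lemma~\ref{normal} applies with this radius. For $f\equiv1$ the resulting rate is $(\delta^{-1}\log\delta^{-1})^{1-1/(2k)}$. Compare the exponent $5/6$ in \cite{Fu09} and its improvement in \cite{PZ09}.
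\end{remark}

\begin{remark}
If $f\to\infty$, as in Theorem~\ref{old}, then $\Om$ need not be bounded. Let $R$ be the radius of $V$. For $\delta$ small and then $B$ large, the function
$$u=\max\big\{\tfrac14R^2\phi_\delta-|z-z_o|^2-B(-r)^{1/2}e^{-A|z-z_o|^2},\ -\tfrac12R^2\big\}$$
extends by a constant to a bounded plurisubharmonic function on $\Om$, with $\LL u(X)\ge|X|^2$ near $z_o$. Following Sibony \cite{Sib81}, add a large multiple of $u$ to a cut-off of $\log|z-a|$. The Schwarz lemma gives $K(a,X)\gtrsim|X|$ for $a$ near $z_o$. This suffices for the reduction to \eqref{disc}.
\end{remark}

\section{Proof of Theorem~\ref{finite}}

We keep the notation of Section~3 and fix an integer $k>m_*$. Note that $m_*\ge m\ge2$. The hypothesis means that $\ord r(z_o+\gamma)\le m\ord\gamma$ for every nonconstant holomorphic germ $\gamma:(\C,0)\to(\C^n,0)$.

\begin{lemma}\label{mult}
If $V$ is small, every holomorphic $\varphi:\Delta\to V$ with
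$$\sup_\Delta|\varphi-\varphi(0)|^k\le\mu,\qquad\int_\Delta|r\circ\varphi|^{1/2}\le\mu^{1/2}$$
satisfies $|\varphi'(0)|\lesssim\mu^{1/m_*}$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of such discs, shrinking to $z_o$, with $|\varphi'(0)|/\mu^{1/m_*}\to\infty$. Then $\mu\to0$. Put $z=\varphi(0)$ and $\tilde\varphi=\varphi-z$. We use D'Angelo's decomposition \cite{DA82}
$$r_z(z+w)=r(z)+2\Re H_z(w)+|F_z(w)|^2-|G_z(w)|^2.$$
Here $H_z,F_z,G_z$ are holomorphic polynomial maps that vanish at $0$ and depend continuously on $z$. Explicitly, if the mixed terms are $Z^*BZ$, with $Z$ the vector of nonconstant monomials, take $F_z=\frac12(I+B)Z$ and $G_z=\frac12(I-B)Z$. We double the number of components of $F_z$ and $G_z$ by appending zeros.

By Lemma~\ref{taylor}, the polarization along $\varphi$ is $O(\mu)$ on $\Delta_\rho^2$. Setting $\omega=0$ gives $|r(z)|+|H_z\circ\tilde\varphi|\lesssim\mu$. Let $T_F$ and $T_G$ be the operators whose columns are the Taylor coefficients of $F_z\circ\tilde\varphi(\rho\zeta)$ and $G_z\circ\tilde\varphi(\rho\zeta)$. By Parseval's identity, $\|T_F^*T_F-T_G^*T_G\|\lesssim\mu$. Operator monotonicity of the square root gives $\||T_F|-|T_G|\|\lesssim\mu^{1/2}$.

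Thanks to the appended zeros, we can restrict both operators to a subspace which contains $(\ker T_F)^\perp+(\ker T_G)^\perp$ and on which they are square matrices. Their polar decompositions give a unitary $Q$ with $\|T_F-QT_G\|\lesssim\mu^{1/2}$. Thus
\begin{equation}\label{small}
|H_z\circ\tilde\varphi|+|(F_z-QG_z)\circ\tilde\varphi|\lesssim\mu^{1/2}\qquad\text{on }\Delta_{\rho/2}.
\end{equation}

Assume $Q\to Q_0$, and write $H,F,G$ for the maps at $z_o$. Let $\gamma$ be a nonconstant curve germ in the smooth hypersurface $\{H=0\}$. The function $v=r(z_o+\gamma)$ has order $j\le m\ord\gamma$. Since $k>m$, its leading homogeneous part $v_j$ is that of $|F\circ\gamma|^2-|G\circ\gamma|^2$, so $v_j$ is not harmonic. By \eqref{levi}, $v_{t\bar t}\ge-C|t|^{j-1}$, so $v_j$ is subharmonic. Its mean on circles is therefore positive. Hence $j$ is even, and the coefficients of $t^{j/2}$ in $F\circ\gamma$ and $G\circ\gamma$ have different lengths. It follows that
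$$\ord\big((F-Q_0G)\circ\gamma\big)\le\tfrac m2\ord\gamma.$$

Let $I$ be the ideal generated by $F-Q_0G$ in the local ring of $\{H=0\}$, and let $\mathfrak m$ be the maximal ideal. By the curve criterion for integral dependence \cite{LT08}, $\mathfrak m^a$ lies in the integral closure of $I^b$ whenever $a/b\ge m/2$. So the Hilbert--Samuel multiplicity $e$ of $I$ is at most $(m/2)^{n-1}$. Moreover, $n-1$ generic linear combinations of the generators generate an ideal of colength $e$; see \cite[Chapters~8 and 11]{HS06}. Thus, for a fixed matrix $\Lambda$, the map $(H,\Lambda(F-Q_0G)):\C^n\to\C^n$ has an isolated zero of multiplicity $e\le m_*/2$ at $0$.

The maps $\Psi=(H_z,\Lambda(F_z-QG_z))$ converge to it. Restricted to a fixed small ball, they are eventually branched coverings of degree $e$ over a fixed neighborhood of $0$. For each $i$, the monic polynomial $\Pi(y,t)=\prod_{\Psi(w)=y}(t-w_i)$ has uniformly bounded holomorphic coefficients in $y$. Since $\Pi(\Psi\circ\tilde\varphi,\tilde\varphi_i)=0$, \eqref{small} gives $|\Pi(0,\tilde\varphi_i)|\lesssim\mu^{1/2}$ on $\Delta_{\rho/2}$. The connected set $\tilde\varphi_i(\Delta_{\rho/2})$ is then covered by $e$ discs of radius $C\mu^{1/(2e)}$. Hence $|\varphi'(0)|\lesssim\mu^{1/(2e)}\le\mu^{1/m_*}$, a contradiction.
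\end{proof}

\noindent{\it Proof of Theorem~\ref{finite}.} Let $\varphi$ be a nonconstant disc as in \eqref{disc}. Let $\zeta_0$ maximize $(\frac12-|\zeta|)^3|\varphi'(\zeta)|$ on $\bar\Delta_{1/2}$. Put $t=\frac12(\frac12-|\zeta_0|)$ and $s=t|\varphi'(\zeta_0)|$, so that the maximum is $8t^2s$. By the choice of $\zeta_0$ and \eqref{mean}, the disc $\varphi_1(\zeta)=\varphi(\zeta_0+t\zeta)$ satisfies
$$|\varphi_1'|\le8s,\qquad\int_\Delta|r\circ\varphi_1|^{1/2}\lesssim t^{-2}\delta^{1/2}.$$
Lemma~\ref{mult} with $\mu=C(t^{-4}\delta+s^k)$ gives
$$s\lesssim t^{-2}\delta^{1/m_*}+s^{k/m_*}.$$
Since $s\lesssim\operatorname{diam}V$ and $k>m_*$, the last term is absorbed when $V$ is small. So $t^2s\lesssim\delta^{1/m_*}$, and $|\varphi'|\lesssim\delta^{1/m_*}$ on $\Delta_{1/4}$. Lemma~\ref{normal} with radius $1/4$ now gives $|\di r(\varphi'(0))|+|\LL r(\varphi'(0))|\lesssim\delta$. This proves \eqref{K2}. \qed

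\section{Proof of Theorem~\ref{sharp}}

\noindent 1) We intersect $\{r=\Re z_2+p(z_1)<0\}$ with a small ball about $0$. The function $p$ will be radial, subharmonic and of class $C^k$, so the domain is pseudoconvex.

For small $\tau$, define $\Theta(\tau)$ by $f(1/\Theta(\tau))=1/\tau$. Then $\Theta(\tau)/\tau^k$ decreases to $0$ as $\tau\downarrow0$. Let $\chi\ge0$ be smooth, supported in $(1/4,2)$, and equal to $1$ on $[1/2,1]$. Let $p_0$ be the radial function with $p_0(0)=0$ and
$$(p_0)_{z\bar z}=\sum_{j\ge j_0}4^j\Theta(2^{-j})\chi(2^j|z|).$$
For small $s=|z|$ we have $(p_0)_{z\bar z}\ge\Theta(s)/s^2$ and $|D^ip_0|\lesssim\Theta(4s)s^{-i}=o(s^{k-i})$. So $p_0$ is $C^k$.

Let $\Lambda$ be smooth, radial and subharmonic, equal to $0$ for $|z|\le1/2$ and to $\log|z|$ for $|z|\ge2$. Given $\delta_j$, put
$$\tau_j=\frac1{f(\delta_j^{-1})},\quad x_j=\delta_j\tau_j^{-k},\quad\mu_j=\frac{\delta_j}{\log(e/x_j)},\quad s_j=(2^j\mu_j)^{1/k}.$$
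Starting from $\delta_0=s_0=1$, choose $\delta_1,\delta_2,\dots$ successively so small that $x_j<1$, that $\gamma\ge4^j$ on $(0,j\delta_j)$, and that
$$100s_j<\tau_j<s_{j-1}/2,\qquad\mu_j\log s_j^{-1}\le2^{-j}\delta_{j-1}.$$
Set $p=p_0+\sum_{j\ge1}\mu_j\Lambda(z/s_j)$. The $j$th term has $C^k$ norm $O(2^{-j})$ on $\Delta$, so $p$ is $C^k$.

To check the $f$-Property, let $\tau=1/f(\delta^{-1})$. Let $\beta$ be smooth with compact support and equal to $|z|^2$ on $\Delta$. For a small fixed $c$, the function $b_\delta=c\delta\beta(z_1/\tau)$ satisfies $(p+b_\delta)_{z\bar z}\gtrsim\delta/\tau^2$ near $0$. Put $\phi_\delta=c\,e^{(r+b_\delta)/\delta}-1$. It satisfies (i), and on $-\delta<r<0$ we have
$$\LL\phi_\delta(X)\gtrsim\tau^{-2}|X_1|^2+\delta^{-2}|\di(r+b_\delta)(X)|^2\gtrsim\tau^{-2}|X|^2.$$

On $|z_1|\le\tau_j/4$ the terms of the series with index less than $j$ vanish. There $p_0$, the $j$th term and the sum of the later terms are all $O(\delta_j)$. Take $q_j=(3s_j,-C\delta_j)$ with $C$ large, and $X=(1,0)$. Then $\delta_\Om(q_j)\approx\delta_j$. The disc with center $q_j$, direction $X$ and radius $\tau_j/8$ lies in $\Om$, so $K(q_j,X)\le8/\tau_j$.

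Since $f(2t)\le2f(t)$, the first term of \eqref{K1} at $(q_j,X)$ is $\approx1/\tau_j$. All summands of $p$ increase with $|z|$, so $|\di r(X)|\gtrsim\mu_j/s_j$ at $q_j$. The second term is therefore at least a constant times
$$\frac{h_k(x_j)\mu_j}{s_j\delta_j}=\frac{2^{-j/k}}{\tau_j}.$$
As $\gamma(\delta_\Om(q_j))\ge4^j$ for large $j$, neither term can be multiplied by $\gamma$.

\medskip\noindent 2) Let $m=2a$. We use the construction of D'Angelo showing that the type is not upper semicontinuous; see \cite{DA82}. Near $0$, let
$$r=\Re z_n+|z_1|^{2a}+\sum_{j=2}^{n-1}|z_j^a-z_nz_{j-1}|^2.$$
Along a curve $\gamma$ through $0$, the pure term $\Re\gamma_n$ cannot cancel the others. If $\ord\gamma_n>2a\ord\gamma$, choose $j<n$ with $\ord\gamma_j=\ord\gamma$. Then the $j$th square has order $2a\ord\gamma$. So the type at $0$ is at most $m$.

Fix $t>0$, as small as we like. Define a disc by $z_n=it-\delta$, $z_{n-1}=\zeta$, and $z_{j-1}=z_j^a/z_n$ for $2\le j\le n-1$. Along it, $r\le-\delta+C_t|\zeta|^{2a^{n-1}}$. Hence the Kobayashi length of its tangent vector at $\zeta=0$ is at most $C_t'\delta^{-1/m_*}$. Letting $\delta\to0$ excludes any larger exponent, in every neighborhood of $0$. \qed

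\section{Application to proper holomorphic maps}

We follow \cite[Section~4]{Kha13}, with Theorem~\ref{main} in place of Theorem~\ref{old}. We need the Hardy--Littlewood lemma in the form of \cite[Lemma~4.1]{Kha13}. Suppose that $G$ is nondecreasing, that $G(s)/s$ is nonincreasing and integrable at $0$, and that $|\nabla u|\lesssim G(\delta_\Om)/\delta_\Om$ on a bounded Lipschitz domain $\Om$. Then $u$ extends continuously to $\bar\Om$, with
$$|u(z)-u(w)|\lesssim\int_0^{|z-w|}\frac{G(s)}s\,ds.$$

\noindent{\it Proof of Theorem~\ref{maps}.} The hypothesis on $-(-r)^\eta$ gives $\delta_{\Om'}(\Psi(z))\lesssim\delta_\Om(z)^\eta$ by \cite[Lemma~8]{DF79}. By Theorem~\ref{main} and compactness of $b\Om'$, for $z$ near $b\Om$,
$$f\big(\delta_{\Om'}(\Psi(z))^{-1}\big)|\Psi'(z)X|\lesssim K_{\Om'}(\Psi(z),\Psi'(z)X)\le K_\Om(z,X)\le\frac{|X|}{\delta_\Om(z)}.$$
Since $f(t)/t$ is nonincreasing, $|\Psi'|\lesssim G(\delta_\Om)/\delta_\Om$ with $G(s)=1/f(s^{-\eta})$. The lemma applies, and
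$$\int_0^h\frac{ds}{sf(s^{-\eta})}=\frac1\eta\int_{h^{-\eta}}^\infty\frac{da}{af(a)}=\frac1{\eta\,g(h^{-\eta})}.$$
This is the required modulus of continuity. \qed

\end{document}
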